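\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\nn}[1]{{|\!|\!|#1|\!|\!|}}
\DeclareMathOperator{\row}{row}

\begin{document}

\title{Fourier restriction and sums of nonlinear Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R$ be a Cantor set of dimension $\delta$ generated by M\"obius maps under a two-sided separation condition, for instance the set of numbers whose partial quotients lie in a given finite set. Let $\mu$ be the Hausdorff measure on $K$. We prove that $f\mapsto\widehat{f\mu}$ is bounded from $L^2(\mu)$ to $L^q(\R)$ for every $q>2/\delta$. The number $2/\delta$ cannot be lowered. It follows that the sum of two such sets has positive Lebesgue measure whenever their dimensions add up to more than $1$. This applies to $C(2)+C(2)$, where $C(2)$ is the set of continued fractions with partial quotients $1$ and $2$. We deduce that the part of the Lagrange spectrum below $\sqrt{12}$ has positive Lebesgue measure.
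\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite Borel measure on $\R$, and write $\widehat{f\mu}(\xi)=\int e^{-i\xi x}f(x)\,d\mu(x)$. We say that $\mu$ has the {\it restriction property} $R(q)$ if there is a constant $C$ with
$$\|\widehat{f\mu}\|_{L^q(\R)}\le C\|f\|_{L^2(\mu)}\qquad\text{for all }f\in L^2(\mu).$$
If $\mu$ is Ahlfors regular of dimension $\delta\in(0,1)$, then $\int_{-N}^N|\widehat\mu|^2\ge cN^{1-\delta}$ for $N\geq1$. So by H\"older's inequality, $R(q)$ is possible only when $q\ge2/\delta$.

In this paper we show that $R(q)$ holds for all $q>2/\delta$ for the natural measures on a class of nonlinear Cantor sets, which includes those defined by continued fractions. We then apply this to the old question of whether the sum of two such sets has positive Lebesgue measure, which comes from the study of the Lagrange spectrum \cite{CF,LMMR}.

We first describe the class. Let $\Phi=\{\phi_a\}_{a\in\A}$ be a finite family of at least two real M\"obius maps. We assume that there are disjoint compact intervals $I,J\subset\R$ such that
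\begin{itemize}
\item[(S1)] each $\phi_a$ is a contraction of $I$, and the sets $\phi_a(I)$ are pairwise disjoint subsets of $I$;
\item[(S2)] each $\phi_a$ has its pole in $J$, and the sets $\phi_a^{-1}(J)$ are pairwise disjoint subsets of $J$.
\end{itemize}
The attractor $K\subset I$ of $\Phi$ is then called a {\it M\"obius Cantor set}. We write $\delta\in(0,1)$ for its Hausdorff dimension and $\mu$ for the normalized $\delta$-dimensional Hausdorff measure on it. Let $\G$ be the set of real M\"obius maps with pole in $J\cup\{\infty\}$. It contains all affine maps. For $g\in\G$ put $\mu_g=\mu\circ g^{-1}$.

The basic example is $\phi_a(x)=1/(a+x)$ with $\A\subset\{1,\ldots,k\}$, where one can take $I=[1/(k+1),1]$ and $J=[-k-1,-1]$. Here $K$ consists of the numbers in $(0,1)$ with all partial quotients in $\A$. It is denoted by $C(k)$ when $\A=\{1,\ldots,k\}$.

Our main theorem is the following.

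\begin{thm}\label{thm-1}
Let $K$ be a M\"obius Cantor set. Then $\mu$ has the property $R(q)$ for every $q>2/\delta$. So does $\mu_g$ for every $g\in\G$.
\end{thm}

The known route to restriction estimates for these measures goes through Fourier decay. By the work of Mockenhaupt \cite{Moc}, Mitsis \cite{Mit} and Bak and Seeger \cite{BS}, a bound $|\widehat\mu(\xi)|\le C|\xi|^{-\beta/2}$ gives $R(q)$ for $q\ge2+4(1-\delta)/\beta$. Such bounds, with small $\beta$, were proved for nonlinear Cantor sets in \cite{Kau,JS,BD,SS}; see \cite{LS} for a recent explicit exponent. Even the best conceivable value $\beta=\delta$ would only give $q\ge4/\delta-2$, and decay and dimension alone do not give more \cite{HL}. Measures with $R(q)$ for all $q>2/\delta$ were constructed by Chen and Seeger \cite{CS} when $1/\delta$ is an integer, and by {\L}aba and Wang \cite{LW} for all $\delta$. These constructions are random, and the second one rests on Bourgain's random $\Lambda(p)$ sets \cite{Bou}. To our knowledge, the full range was not known for any dynamically defined Cantor set.

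Theorem \ref{thm-1} is derived from an estimate for the large values of exponential sums. It implies that the discretizations of $K$ are $\Lambda(p)$ sets with $p=2/\delta$, up to a loss of $N^\epsilon$.

\begin{thm}\label{thm-2}
Let $K$ be a M\"obius Cantor set and $\epsilon>0$. There is a constant $C$ such that for every $N\ge1$, every $N^{-1}$-separated set $P\subset K$, every $1$-separated set $T\subset[0,N]$ and all complex numbers $c_x$,
$$\sum_{\xi\in T}\Big|\sum_{x\in P}c_xe^{i\xi x}\Big|^2\le CN^{\delta+\epsilon}|T|^{1-\delta}\sum_{x\in P}|c_x|^2.$$
\end{thm}

We next turn to sums. Hall \cite{Hal} proved that $C(4)+C(4)$ is an interval. Suppose that two regular Cantor sets $K,K'$ have dimensions adding up to more than $1$. Marstrand's theorem shows that $K+tK'$ has positive measure for almost every $t$, and Moreira and Yoccoz \cite{MY} proved that $K+K'$ contains an interval for generic pairs. Neither result applies to a prescribed pair. For prescribed nonlinear pairs one knows that the sum has dimension $1$; see \cite{HS,Mor}. We obtain positive measure for every pair in our class.

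\begin{thm}\label{thm-3}
Let $K_1,\ldots,K_k$ be M\"obius Cantor sets with dimensions $\delta_i$ and measures $\mu_i$. Let $g_i$ belong to the class $\G$ of $K_i$.
\begin{itemize}
\item[(i)] If $\sum\delta_i>1$, then the convolution of the measures $\mu_i\circ g_i^{-1}$ has a density in $L^2$, and $g_1(K_1)+\cdots+g_k(K_k)$ has positive Lebesgue measure.
\item[(ii)] If $\sum\delta_i>2$, then the density is continuous and the sum contains an interval.
\end{itemize}
\end{thm}

No incommensurability between the sets is assumed, and they may coincide. For linear Cantor sets, the convolution in (i) can be singular even when the contraction ratios are incommensurable \cite{NPS}.

Since $\dim_HC(2)=0.531\ldots$ \cite{Goo}, Theorem \ref{thm-3} covers $C(2)+C(2)$. This sum governs the {\it Lagrange spectrum} $L$ near $\sqrt{12}$, where $L$ is the set of finite values of $\limsup_{n\to\infty}(n\,{\rm dist}(nx,\Z))^{-1}$ for irrational $x$. Moreira \cite{Mor} showed that $L\cap(-\infty,\sqrt{12})$ has Hausdorff dimension $1$. As far as we know, it has been open whether either set has positive measure.

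\begin{thm}\label{thm-4}
The sets $C(2)+C(2)$ and $L\cap(-\infty,\sqrt{12})$ have positive Lebesgue measure.
\end{thm}

Both sets are expected to contain intervals (see \cite{LMMR}), and we do not prove this. We also do not decide the endpoint $q=2/\delta$ in Theorem \ref{thm-1}, and our constants are not effective.

The proof of Theorem \ref{thm-2} is built on an idea of Feng, Huang and Rao \cite{FHR}. They magnify an affine embedding of one Cantor set into another, use incommensurability to see that every small dilation factor occurs among the magnifications, and then average the Fourier transform over the dilation factor to reach a contradiction. We treat a pair $(P,T)$ which violates the estimate in the same way. Its magnifications are pairs of the same kind, and $P$ enters each of them with a dilation factor. For our sets, nonlinearity takes the place of incommensurability: apart from very few points of $K$, the dilation factors cannot stay in a thin set for most of the time. An average over the dilation factor then shows that most magnified pairs obey a better bound than the worst pair does. Since the bound for $(P,T)$ is at most the product of the bounds for its magnifications, the worst exponent must be zero.

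Several other ingredients come from earlier work. The scheme of improving a sharp submultiplicative exponent is that of Shmerkin \cite{Shm}. Lemma \ref{lem-prod} uses the factorization behind the fast Fourier transform, which Dyatlov and Jin \cite{DJ} applied to Cantor sets. In Lemma \ref{lem-erg}, the averaged entropy is the one used by Varj\'u \cite{Var}, Step 1 is a form of Ledrappier's invariance principle \cite{Led}, and the quantity $\theta$ is the temporal distance familiar from Dolgopyat's work \cite{Dol}. The average over dilations is computed as in Gallagher's lemma \cite{Gal}. The removal of $N^\epsilon$ combines the Stein--Tomas argument with the local estimate, in the spirit of \cite{Tao,LW}.

Section \ref{S-2} deals with the dilation factors, and Section \ref{S-3} with the average over them. Theorem \ref{thm-2} is proved in Section \ref{S-4}, Theorem \ref{thm-1} in Section \ref{S-5}, and Theorems \ref{thm-3} and \ref{thm-4} in Section \ref{S-6}.

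\section{Magnified copies of $K$ and their dilation factors}\label{S-2}

The aim of this section is Proposition \ref{pro-trap}. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\Phi$ unless we say otherwise.

Fix $x_0\in K$. For a non-empty word $w=a_1\ldots a_k$ put $\phi_w=\phi_{a_1}\circ\cdots\circ\phi_{a_k}$ and
$$r(w)=|\phi_w'(x_0)|,\qquad u(w)=\phi_w(x_0)\in K,\qquad z(w)=\phi_w^{-1}(\infty)\in J.$$
Every M\"obius map satisfies $(\phi x-\phi x')^2=|\phi'(x)\phi'(x')|(x-x')^2$. Taking $x\in I$ and $x'\in\phi_w^{-1}(J)$, we find that
\begin{equation}\label{e-dist}
|\phi_w'|\asymp r(w)\text{ on }I,\qquad |(\phi_w^{-1})'|\asymp r(w)\text{ on }J.
\end{equation}
In particular $r(ww')\asymp r(w)r(w')$. It is standard \cite{Fal} that $\mu$ is Ahlfors regular of dimension $\delta$, and that $\mu(\phi_wE)=\int_E|\phi_w'|^\delta d\mu$ for Borel sets $E\subset K$. Hence there are $O(\rho^{-\delta})$ words with $r(w)\asymp\rho$, and only $O(1)$ of them have $u(w)$ in a given interval of length $\rho$.

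A map $g\in\G$ with pole $z$ can be written as
\begin{equation}\label{e-h}
g(u)=g(x_0)+g'(x_0)h_z(u),\qquad h_z(u)=\frac{(u-x_0)(x_0-z)}{u-z},
\end{equation}
where $h_\infty(u)=u-x_0$. A {\it copy} of $K$ is a set $g(K)$ with $g\in\G$ and $|g'(x_0)|\ge1$. The class of copies contains the sets $h_z(K)$ for $z\in J$, and it is closed under translations and under dilations by factors at least $1$. An {\it $N$-sample} is a non-empty $N^{-1}$-separated subset of $[0,1)$ which lies in a copy. It has $O((\rho N)^\delta)$ points in each interval of length $\rho\ge1/N$.

Fix a copy $g(K)$, a large constant $C_0$, and an integer $Q$ which is large compared with $C_0$. Each $x\in g(K)$ is coded by an infinite word. For $j\ge1$ let $w_j=w_j(x)$ be its shortest prefix $w$ with $Q^j|(g\phi_w)'(x_0)|\le C_0$. Put
$$a_j=Q^j|(g\phi_{w_j})'(x_0)|,\qquad\alpha_j=\ln a_j.$$
We call $a_j$ the {\it dilation factor} at time $j$. It is comparable to $C_0$. By (S1), the distance from $g\phi_w(K)$ to the rest of $g(K)$ is $\gtrsim|(g\phi_w)'(x_0)|$. So we can fix $C_0$, depending only on $\Phi$, such that
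\begin{equation}\label{e-loc}
w_j(x)=w_j(x')\qquad\text{whenever }|x-x'|\le Q^{-j}.
\end{equation}
Then $a_j\in[A^{-1},A]$ for a constant $A$ depending only on $\Phi$.

For $j\ge2$ write $w_j=w_{j-1}b_j$. The words $b_j$ are called {\it blocks}. They are non-empty, and their lengths are bounded in terms of $Q$. We write $b_{(i,j]}$ for the string $(b_{i+1},\ldots,b_j)$, and we apply $r,u,z$ to strings by concatenating them. A string is {\it admissible} if it arises in this way from some point of some copy. An admissible string $U$ of $m$ blocks has $r(U)\asymp Q^{-m}$.

Let $1\le n<j$, $W=b_{(j-n,j]}$ and $U=b_{(j,j+m]}$. By \eqref{e-dist}, the pole of $g\phi_{w_j}$ is $z(W)+O(Q^{-n})$. The chain rule therefore gives
\begin{equation}\label{e-coc}
\begin{split}
\alpha_{j+m}&=\alpha_j+\tau(W,U)+O(Q^{-n}),\\
\tau(W,U)&:=\ln(Q^mr(U))+2\ln\Big|\frac{x_0-z(W)}{u(U)-z(W)}\Big|.
\end{split}
\end{equation}
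In the rest of this section, implied constants may also depend on $Q$.

\begin{lem}\label{lem-parse}
A given word is the concatenation of $O(m^4)$ admissible strings of $m$ blocks. In all, there are $O(m^4Q^{\delta m})$ admissible strings of $m$ blocks.
\end{lem}

\begin{proof}
Suppose that the string follows $w_j$, and write $Q^j|(g\phi_{w_j})'(u)|=(cu+d)^{-2}$. For a prefix $v$ of the given word and $1\le i\le m$, the inequality $Q^{j+i}|(g\phi_{w_jv})'(x_0)|\le C_0$ reads
$$|cu(v)+d|\ge(Q^ir(v)/C_0)^{1/2}.$$
The division into blocks is determined by which of these $O(m^2)$ inequalities hold. The corresponding lines cut the $(c,d)$-plane into $O(m^4)$ faces. This proves the first claim, and the second follows from it.
\end{proof}

Fix $\kappa\in(0,1)$ and $C_1\ge1$. A {\it family of targets} assigns a set $B_{i,t}(\beta)$ to each $i\in\N$, each $t\in\{2,4,8,\ldots\}$ and each string $\beta$ of $3t$ blocks. This set is required to be a union of at most $C_1Q^{(1-\kappa)t}$ intervals $[kQ^{-t},(k+1)Q^{-t}]$, $k\in\Z$. A time $i>2t_0$ is {\it $t_0$-trapped} for $x$ if
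$$\alpha_i\in B_{i,t}(b_{(i-2t,i+t]})\qquad\text{for all }t\in\{2,4,\ldots,t_0\}.$$

\begin{prop}\label{pro-trap}
Given $Q,\kappa,C_1$ and $\zeta\in(0,1)$, there are a power $t_0$ of $2$ and an integer $n_0$ with the following property. For every $n\ge n_0$, every $Q^n$-sample $P$ and every family of targets, at most $Q^{2\zeta\delta n}$ points of $P$ have $(1-\zeta)n$ or more $t_0$-trapped times in $[1,n]$.
\end{prop}

We deduce this from a lemma on stationary processes. Entropies and $\log$ are taken to base $Q$. Consider a stationary process $(b_i,\alpha_i,e_i)_{i\in\Z}$ in which the $e_i$ take values in a compact metric space, $|\alpha_i|\le\ln A$, all the strings $b_{(i,j]}$ are admissible, and \eqref{e-coc} holds for all $j\in\Z$ and $m,n\ge1$. Let $\B_{(i,j]}$ be the $\sigma$-algebra generated by $b_{(i,j]}$ and the whole sequence $(e_k)_{k\in\Z}$. Put
$$h=H(b_1\mid\B_{(-\infty,0]})=H(b_0\mid\B_{(0,\infty)})=\lim_{m\to\infty}\tfrac1mH(b_{(0,m]}\mid(e_k)_{k\in\Z}).$$

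\begin{lem}\label{lem-erg}
If the process is ergodic and $h>0$, then
$$H(\lfloor Q^t\alpha_0\rfloor\mid\B_{(-2t,t]})=t-o(t)\qquad\text{as }t\to\infty.$$
\end{lem}

\begin{proof}
Let $\omega$ be uniform on $[0,1]$ and independent of the process. For a bounded random variable $Y$ and a $\sigma$-algebra $\mathcal C$, let $H_t(Y\mid\mathcal C)$ be the conditional differential entropy of $Q^tY+\omega$. Equivalently,
$$H_t(Y\mid\mathcal C)=\int_0^1H(\lfloor Q^tY+v\rfloor\mid\mathcal C)\,dv.$$
This differs from $H(\lfloor Q^tY\rfloor\mid\mathcal C)$ by at most $1$, and it is unchanged if a $\mathcal C$-measurable variable is added to $Y$. If $|Y-Y'|\le\eta Q^{-t}$ with $\eta\le1/2$, then the two integer parts differ by at most $1$, and they agree outside a set of $v$ of measure $\eta$. So $H_t(Y\mid\mathcal C)$ and $H_t(Y'\mid\mathcal C)$ differ by at most $\psi(\eta)$, where $\psi(\eta)\to0$ as $\eta\to0$. We write $\mathbf I$ for mutual information, and put
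$$D(t,n)=H_t(\alpha_0\mid\B_{(-n,0]}),\qquad\epsilon_n=H(b_1\mid\B_{(-n,0]})-h.$$
The numbers $\epsilon_n$ decrease to $0$.

\smallskip
{\it Step 1. The dilation factor does not influence the future.} By \eqref{e-coc}, $\alpha_m-\alpha_0$ is $\B_{(-\infty,m]}$-measurable. With stationarity this gives
$$H_t(\alpha_0\mid\B_{(-\infty,m]})=H_t(\alpha_m\mid\B_{(-\infty,m]})=H_t(\alpha_0\mid\B_{(-\infty,0]}).$$
So $Q^t\alpha_0+\omega$ and $b_{(0,m]}$ are conditionally independent given $\B_{(-\infty,0]}$. Hence
\begin{equation}\label{e-fut}
\mathbf I\big(b_{(0,m]}\,;\,Q^t\alpha_0+\omega,\,b_{(-\infty,0]}\mid\B_{(-n,0]}\big)=H(b_{(0,m]}\mid\B_{(-n,0]})-mh\le m\epsilon_n.
\end{equation}

\smallskip
{\it Step 2. The remote past does not influence the dilation factor.} We have $D(t,n+m)=H_t(\alpha_m\mid\B_{(-n,m]})$. By \eqref{e-coc} we may replace $\alpha_m$ by $\alpha_0$ here, at a cost of $\psi(CQ^{t-n})$. By \eqref{e-fut} we may then drop $b_{(0,m]}$ from the condition, at a cost of $m\epsilon_n$. Thus, when $n-t$ is large,
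\begin{equation}\label{e-past}
0\le D(t,n)-D(t,n+m)\le\psi(CQ^{t-n})+m\epsilon_n.
\end{equation}

\smallskip
{\it Step 3. The temporal distance is not small.} For $\ell,t\in\N$ put
$$V=b_{(-t-\ell,-t]},\qquad W=b_{(-t,0]},\qquad U=b_{(0,\ell]},\qquad\mathcal W=\B_{(-t,0]}.$$
Besides the true law we use a law $\PP^*$, under which four strings $V,V',U,U'$ are conditionally independent given $\mathcal W$. The first two have the true conditional law of $V$, and the last two have that of $U$. Let
$$\theta=Q^t\big(\tau(VW,U)-\tau(V'W,U)+\tau(V'W,U')-\tau(VW,U')\big).$$
The mixed derivative of $\ln|u-z|$ is $(u-z)^{-2}\asymp1$ on $I\times J$, and $z(VW)=\phi_W^{-1}(z(V))$. So \eqref{e-dist} yields
$$|\theta|\asymp|u(U)-u(U')|\,|z(V)-z(V')|\lesssim1.$$
We claim that for every $\eta>0$ there is $c>0$ such that
\begin{equation}\label{e-theta}
\PP^*(|\theta|\ge c)\ge1-\eta\qquad\text{for all large $\ell$ and $t$.}
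\end{equation}

Let $k$ be the largest length of a block, and let $\ell>km$. If $U$ and $U'$ begin with the same $km$ letters, then by Lemma \ref{lem-parse} the first $m$ blocks of $U'$ form one of $O(m^5)$ strings determined by $U$. The probability of this is at most $O(m^5Q^{-hm/2})$, plus the probability that the value of $b_{(0,m]}$ has conditional probability greater than $Q^{-hm/2}$ given $\mathcal W$. By the ergodic theorem, the conditional probability of this value given $\B_{(-\infty,0]}$ is almost surely $Q^{-hm+o(m)}$. By martingale convergence, we can therefore fix $m$ so that the total is less than $\eta/2$ for all large $t$.

The same argument with time reversed bounds the probability that $V$ and $V'$ end with the same $km$ letters. Outside these two events, (S1) and (S2) bound $|u(U)-u(U')|$ and $|z(V)-z(V')|$ from below in terms of $km$. This proves \eqref{e-theta}.

\smallskip
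{\it Step 4. Almost invariance under translation by $\theta$.} In this step, $o(1)$ denotes a non-negative quantity whose upper limit as $t\to\infty$ tends to $0$ as $\ell\to\infty$. Let $f_V$ be the conditional density of $Q^t\alpha_0+\omega$ given $\mathcal W$ and $V$. Let $f^U$ be that of $Q^t\alpha_\ell+\omega$ given $\mathcal W$ and $U$. By \eqref{e-fut},
$$\mathbf I(Q^t\alpha_0+\omega\,;U\mid\mathcal W,V)=o(1),\qquad\mathbf I(V;U\mid\mathcal W)=o(1).$$
By stationarity and \eqref{e-past},
$$\mathbf I(Q^t\alpha_\ell+\omega\,;V\mid\mathcal W,U)=D(t,t+\ell)-D(t,t+2\ell)=o(1).$$
By Pinsker's inequality, the conditional densities of $Q^t\alpha_0+\omega$ and $Q^t\alpha_\ell+\omega$ given $\mathcal W,V,U$ are at mean $L^1$ distance $o(1)$ from $f_V$ and $f^U$ respectively. Also $Q^t(\alpha_\ell-\alpha_0)=Q^t\tau(VW,U)+O(Q^{-\ell})$, and the error term changes these densities by $O(Q^{-\ell})$ in $L^1$. Therefore
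$$\mathbb E\,\|f_V(\cdot-Q^t\tau(VW,U))-f^U\|_1=o(1).$$
Since $\mathbf I(V;U\mid\mathcal W)=o(1)$, the same holds under $\PP^*$. Applying it to the four pairs $(V,U)$, $(V',U)$, $(V',U')$, $(V,U')$, we get
\begin{equation}\label{e-inv}
\mathbb E^*\|f_V(\cdot-\theta)-f_V\|_1=o(1).
\end{equation}

\smallskip
{\it Step 5. Conclusion.} Fix $\eta>0$, take $c$ as in \eqref{e-theta}, and let $s\in\N$. For a random variable $Z$ with law $f$, put $F(f)=H(\lfloor Z\rfloor\mid\lfloor Q^{-s}Z\rfloor)$. The functional $F$ is concave and uniformly continuous in total variation.

Suppose that $c\le|\theta|\lesssim1$, and put $k'=\lceil Q^s/|\theta|\rceil$. The average of the translates $f(\cdot-i\theta)$, $0\le i<k'$, is within $k'\|f(\cdot-\theta)-f\|_1$ of $f$. It is a mixture of uniform distributions on progressions of $k'$ terms with difference $\theta$. Each of these meets at most two of the intervals $[iQ^s,(i+1)Q^s)$ and gives mass $O(Q^{-s})$ to every unit interval. Hence $F(f)\ge s-O(1)$ whenever $\|f(\cdot-\theta)-f\|_1$ is small enough in terms of $c$ and $s$. Here and below, $O(1)$ does not depend on $c$, $s$ or $\ell$.

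By \eqref{e-theta} and \eqref{e-inv}, we can fix $\ell$ so that for all large $t$,
$$D(t,t+\ell)-D(t-s,t+\ell)=\mathbb EF(f_V)+O(1)\ge(1-2\eta)s-O(1).$$
By \eqref{e-past} we may also assume that $D(t-s,t+\ell)\ge D(t-s,t-s+\ell)-1$. If $s$ was chosen large, iteration gives $D(t,t+\ell)\ge(1-3\eta)t$ for all large $t$. Finally, \eqref{e-fut} and \eqref{e-past} give
$$H_t(\alpha_0\mid\B_{(-2t,t]})\ge D(t,2t)-t\epsilon_{2t}\ge D(t,t+\ell)-1-2t\epsilon_t.$$
Since $\eta$ is arbitrary and the upper bound is trivial, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-trap}]
Suppose that the statement fails. Then for each $t_0$ there are $n\ge t_0^2$, a family of targets, and a $Q^n$-sample $E$ with $|E|>Q^{2\zeta\delta n}$, all of whose points have at least $(1-\zeta)n$ trapped times. We discard the target intervals which miss $[-\ln A,\ln A]$. Then $e_i=(B_{i,t})_t$ lies in a fixed product of finite sets.

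Choose $x\in E$ and $i\in\{1,\ldots,n\}$ uniformly and independently. Consider the law of $(b_{i+k}(x),\alpha_{i+k}(x),e_{i+k})_{k\in\Z}$, where the terms with $i+k<2$ are defined arbitrarily. Let $\PP$ be a weak limit point of these laws as $t_0\to\infty$. It is the law of a stationary process of the kind described above.

Let $\Omega$ be the event that $\alpha_0\in B_{0,t}(b_{(-2t,t]})$ for all $t\in\{2,4,8,\ldots\}$. Each finite set of these conditions defines a closed set, so $\PP(\Omega)\ge1-\zeta$.

The word $w_1$ takes $O(1)$ values on $E$, and $w_n$ determines $x$ up to $O(1)$ choices. So $H(b_{(1,n]}(x))\ge2\zeta\delta n-O(1)$. By subadditivity, for fixed $m$ the average over $i$ of $H(b_{(i,i+m]}(x))$ is at least $2\zeta\delta m-o(1)$. The sequence $(e_{i+k})_k$ is a function of $i$ alone. So the same lower bound holds for the entropy of $b_{(i,i+m]}(x)$, with $i$ random, conditioned on any finite number of the coordinates $B_{i+k,t}$. It follows that $h\ge2\zeta\delta$ for $\PP$.

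The relative entropy $h$ is the integral of the corresponding entropies of the ergodic components of $\PP$. Each of these is at most $\delta$, by Lemma \ref{lem-parse}. Hence the components with $h>0$ have total weight at least $2\zeta$. Let $\PP'$ be one of them. The set $B_{0,t}(b_{(-2t,t]})$ is $\B_{(-2t,t]}$-measurable, so under $\PP'$,
$$H(\lfloor Q^t\alpha_0\rfloor\mid\B_{(-2t,t]})\le t-\kappa t\,\PP'(\Omega)+\log C_1+O(1).$$
By Lemma \ref{lem-erg}, $\PP'(\Omega)=0$. Thus $\PP(\Omega)\le1-2\zeta$, which is a contradiction.
\end{proof}

\section{A norm on matrices and the average over dilations}\label{S-3}

In this section we introduce a sharp exponent $\sigma$, and we show that it can be improved for most dilation factors. The operator norm is too rigid for this purpose. We replace it by a norm which also records how many singular values are large.

Fix an integer $\nu\ge4$. From now on implied constants may depend on $\nu$ and $\epsilon$, but not on $Q$. For a finite matrix $G=(G(x,y))$, let $\|G\|$ be the operator norm, $\|G\|_\nu$ the Schatten norm, and $\row(G)$ the largest Euclidean norm of a row. We write $1_XG$ and $G1_Y$ for the restrictions of $G$ to a set $X$ of rows and to a set $Y$ of columns. Define the norm
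$$\nn G=\max_{X\ne\emptyset}|X|^{-1/\nu}\|1_XG\|_\nu.$$
It does not increase when rows or columns are multiplied by numbers of modulus at most $1$. Expanding the exponential, we get for real functions $f_1,f_2$
\begin{equation}\label{e-mult}
\nn{(e^{if_1(x)f_2(y)}G(x,y))}\le e^{\|f_1\|_\infty\|f_2\|_\infty}\nn G.
\end{equation}
If $G$ has $n$ rows, then
\begin{equation}\label{e-n1}
\nn G\le\|G\|\le n^{1/\nu}\nn G,\qquad\nn G^\nu\le\|G\|^{\nu-2}\row(G)^2.
\end{equation}
Since $\|1_XG\|_4^4=\|1_XGG^*1_X\|_2^2$, we also have
\begin{equation}\label{e-n2}
\nn{1_XG}^\nu\le\|G\|^{\nu-4}\max_{x\in X}\sum_{x'}|GG^*(x',x)|^2.
\end{equation}

The next lemma is a converse to the last inequality in \eqref{e-n1}.

\begin{lem}\label{lem-dec}
Let $G$ have at most $n$ rows, let $\nn G\le\rho$, and let $\Lambda\ge1+\log_2n$ be an integer. Then $G=\sum_sG_s$, where $s$ runs over the numbers $2^i$ with $|i|\le\Lambda$, and
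$$\|G_s\|\le\Lambda s\rho,\qquad\row(G_s)\le2^{\nu/2}s^{1-\nu/2}\rho.$$
Moreover $G_s=0$ if $s>2n^{1/\nu}$, and for all $X$ and $Y$,
$$\|1_XG_s\|\le\Lambda\|1_XG\|,\qquad\|G_s1_Y\|\le\Lambda\|G1_Y\|.$$
\end{lem}

\begin{proof}
For a set $U$ of rows, let $G_{U,s}$ be the part of the singular value decomposition of $1_UG$ with singular values in $(s\rho/2,s\rho]$. For the smallest $s$ we use $[0,s\rho]$ instead; in that case the bound on the rows is trivial. Summing over the other $s$, we have
$$\sum_s(s\rho/2)^{\nu-2}\|G_{U,s}\|_2^2\le\|1_UG\|_\nu^\nu\le|U|\rho^\nu.$$
So for at least half of the $x\in U$, row $x$ of $G_{U,s}$ has norm at most $2^{\nu/2}s^{1-\nu/2}\rho$ for every $s$.

Start with the set $U$ of all rows, define $G_s$ to be $G_{U,s}$ on these good rows, and repeat with the set of remaining rows. This stops after at most $\Lambda$ rounds. The other claims hold because $G_{U,s}=\Pi1_UG=1_UG\Pi'$ for some orthogonal projections $\Pi,\Pi'$.
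\end{proof}

Let $P,T\subset[0,1)$ be $Q^{-n}$-separated. For $x\in P$ and $0\le j\le n$, let $x_{[j]}$ be the smallest point of $P$ in the interval $[kQ^{-j},(k+1)Q^{-j})$ which contains $x$. Define $y_{[j]}$ for $y\in T$ in the same way. Thus $x_{[n]}=x$, while $x_{[0]}$ does not depend on $x$.

Let $0\le j<j'\le n$. If we fix $x_{[j]}$ and $y_{[n-j']}$, we obtain the {\it magnified matrix} for $(j,j']$,
$$\Big(\exp\big(iQ^n(x_{[j']}-x_{[j]})y_{[n-j]}\big)\Big).$$
Its rows are indexed by the possible values of $x_{[j']}$, and its columns by those of $y_{[n-j]}$.

\begin{lem}\label{lem-prod}
Let $0=j_0<\cdots<j_k=n$, and let
$$G(x,y)=e^{iQ^nxy}\prod_{l=1}^k\chi_l(x_{[j_l]},y_{[n-j_l]}),$$
where the $\chi_l$ take the values $0$ and $1$. Suppose that every magnified matrix for $(j_{l-1},j_l]$, restricted to the rows on which $\chi_l=1$, has $\nn\cdot$-norm at most $\rho_l$. Then
$$\nn G\le\prod_{l=1}^kC\big((j_l-j_{l-1})\ln Q\big)^2\rho_l.$$
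\end{lem}

\begin{proof}
We have
$$xy=x_{[0]}y+\sum_l(x_{[j_l]}-x_{[j_{l-1}]})y_{[n-j_{l-1}]}+\sum_l(x_{[j_l]}-x_{[j_{l-1}]})(y-y_{[n-j_{l-1}]}).$$
The first term only gives a factor in each column. By \eqref{e-mult}, each term of the last sum can be removed at the cost of a factor $e$. What remains has entries
$$\prod_{l=1}^kG_l(x_{[j_l]},y_{[n-j_{l-1}]}),$$
where $G_l$ is the relevant restricted magnified matrix.

A matrix of this form is a product of $k$ block-diagonal matrices. The $l$-th one maps functions of $(x_{[j_{l-1}]},y_{[n-j_{l-1}]})$ to functions of $(x_{[j_l]},y_{[n-j_l]})$. So its operator norm is at most $\prod_l\max\|G_l\|$. Summing over $y$ from the finest level to the coarsest, we see that its rows have norm at most $\prod_l\max\row(G_l)$.

Now decompose every $G_l$ by Lemma \ref{lem-dec}, with $\Lambda_l\asymp(j_l-j_{l-1})\ln Q$. Apply these two bounds and \eqref{e-n1} to the term indexed by $(s_1,\ldots,s_k)$. The powers of $s_l$ cancel, so this term has $\nn\cdot$-norm at most $\prod_lC\Lambda_l\rho_l$. There are $\prod_l(2\Lambda_l+1)$ terms.
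\end{proof}

Let $M(N)$ be the least number such that
$$\nn{(e^{iNxy})_{x\in P,\,y\in T}}\le M(N)N^{\delta/2}|T|^{(1-\delta)/2}$$
for all $N$-samples $P$ and all $N^{-1}$-separated sets $T\subset[0,1)$. Put
$$\sigma=\limsup_{N\to\infty}\frac{\ln M(N)}{\ln N}<\infty,\qquad\gamma=\frac\delta\nu,\qquad\kappa=\frac\gamma{4\nu}.$$
For every $\epsilon>0$, the matrices $G=(e^{iNxy})$ above satisfy
\begin{equation}\label{e-sig}
\nn G\lesssim N^{\sigma+\epsilon+\delta/2}|T|^{(1-\delta)/2},\qquad\|G\|\lesssim N^{\sigma+\epsilon+\gamma+\delta/2}|T|^{(1-\delta)/2}.
\end{equation}
By the triangle inequality, these bounds persist if $P$ and $T$ are unions of $O(1)$ translates of such sets. In particular they hold for $(e^{iaNxy})$ with $a\in[A^{-1},A]$, since $a$ can be absorbed into $T$.

\begin{prop}\label{pro-gain}
Suppose that $\sigma\ge7\gamma$. Let $N\ge2$, let $P$ be an $N$-sample, and let $T\subset[0,1)$ be $N^{-1}$-separated. Then there are sets $E_x$, $x\in P$, each a union of $O(N^{1-\kappa})$ intervals of length $1/N$, such that for every $a\in[A^{-1},A]$,
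$$\nn{(1_{\{a\notin E_x\}}\,e^{iaNxy})_{x\in P,\,y\in T}}\lesssim N^{\sigma-\kappa+\delta/2}|T|^{(1-\delta)/2}.$$
\end{prop}

\begin{proof}
Put $R=N^{1/2}$, $S=N^{1/4}$ and $\epsilon=\kappa/2$. Call the intervals $[k/R,(k+1)/R)$ cells. Let $\bar x$ and $\bar y$ be the smallest points of $P$ and $T$ in the cells of $x$ and $y$. By splitting $T$ into $O(\ln N)$ parts, we may assume that it meets $t_2$ cells and has between $t_1/2$ and $t_1$ points in each. The logarithmic losses will be absorbed at the end.

\smallskip
{\it Step 1. Factorization.} Divide $[A^{-1},A]$ into $O(R)$ intervals of length at most $1/R$, and fix one of them, with left endpoint $a_*$. Write its points as $a=a_*+(m+m')/N$, with an integer $0\le m\le R$ and $m'\in[0,1)$. Then
\begin{align*}
aNxy={}&a_*N\bar x(y-\bar y)+a_*N(x-\bar x)\bar y+(a_*N+m)\bar x\bar y\\
&+\big[a_*N(x-\bar x)(y-\bar y)+m(x-\bar x)y+m\bar x(y-\bar y)+m'xy\big].
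\end{align*}
By \eqref{e-mult} we can discard the four terms in brackets. We are left with
\begin{equation}\label{e-fac}
G^m(x,y)=X_{\bar y}(\bar x,y)\,Y_{\bar x}(x,\bar y)\,e^{i(a_*N+m)\bar x\bar y},
\end{equation}
where $X_{\bar y}(\bar x,y)=e^{ia_*N\bar x(y-\bar y)}$ and $Y_{\bar x}(x,\bar y)=e^{ia_*N(x-\bar x)\bar y}$. The matrices $X_{\bar y}$ and $Y_{\bar x}$ do not depend on $m$. After magnifying the cells, we can apply \eqref{e-sig} with $R$ in place of $N$. This gives $\nn{X_{\bar y}}\le\rho_1$ and $\nn{Y_{\bar x}}\le\rho_2$, where
$$\rho_l=CR^{\sigma+\epsilon+\delta/2}t_l^{(1-\delta)/2},\qquad\rho_1\rho_2\lesssim N^{\sigma+\epsilon+\delta/2}|T|^{(1-\delta)/2}.$$

\smallskip
{\it Step 2. Localized pieces are smaller.} Let $\Delta$ be an interval of length $2/S$. The magnified columns of $X_{\bar y}$ can be split into $O(S)$ sets $T_l$ which are $S^{-1}$-separated. We magnify $\Delta$ as well, and apply \eqref{e-sig} with $S$ in place of $N$. By H\"older's inequality,
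$$\|1_\Delta X_{\bar y}\|^2\lesssim S^{2(\sigma+\epsilon+\gamma)+\delta}\sum_l|T_l|^{1-\delta}\lesssim S^{2(\sigma+\epsilon+\gamma)+2\delta}t_1^{1-\delta}.$$
The magnified rows of $Y_{\bar x}$ can be split into $O(S^\delta)$ sets which are $S$-samples. So the same bound holds for $\|Y_{\bar x}1_\Delta\|^2$, with $t_2$ in place of $t_1$. As $\sigma\ge7\gamma$, we obtain
\begin{equation}\label{e-local}
\|1_\Delta X_{\bar y}\|\lesssim R^{-3\gamma}\rho_1,\qquad\|Y_{\bar x}1_\Delta\|\lesssim R^{-3\gamma}\rho_2.
\end{equation}

Decompose all the $X_{\bar y}$ and $Y_{\bar x}$ by Lemma \ref{lem-dec}, with $\Lambda\asymp\ln N$. This writes $G^m$ as a sum of $O(\Lambda^2)$ matrices of the form \eqref{e-fac}, indexed by pairs $s_1,s_2\lesssim R^\gamma$. We fix one pair, and from now on $X_{\bar y}$, $Y_{\bar x}$ and $G^m$ denote the corresponding pieces. Put
$$\lambda_l=\Lambda s_l\rho_l,\qquad\eta_l=2^{\nu/2}s_l^{1-\nu/2}\rho_l,\qquad\lambda=\lambda_1\lambda_2,\qquad\eta=\eta_1\eta_2.$$
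Thus $\lambda_l$ and $\eta_l$ bound the operator norms and the row norms of the pieces, and
$$\|G^m\|\le\lambda,\qquad\lambda^{\nu-2}\eta^2\lesssim(\Lambda^2\rho_1\rho_2)^\nu.$$
If $s_1s_2\le R^{-\gamma}$, then $\nn{G^m}\le\Lambda^2R^{-\gamma}\rho_1\rho_2$ for every $m$, and this is enough. Otherwise $s_1,s_2\gtrsim R^{-2\gamma}$. By \eqref{e-local} and Lemma \ref{lem-dec}, the pieces then satisfy
\begin{equation}\label{e-local2}
\|1_\Delta X_{\bar y}\|\lesssim R^{-\gamma}\lambda_1,\qquad\|Y_{\bar x}1_\Delta\|\lesssim R^{-\gamma}\lambda_2.
\end{equation}

\smallskip
{\it Step 3. The average over dilations.} Fix $x\in P$. Multiplying out \eqref{e-fac}, we find that
$$F_m(x):=\sum_{x'}|G^m(G^m)^*(x',x)|^2=\sum_{\bar x'}\big\|Y_{\bar x'}\big(e^{im(\bar x'-\bar x)\bar y}v_{\bar x'}(\bar y)\big)_{\bar y}\big\|^2,$$
where the vectors $v_{\bar x'}$ do not depend on $m$ and
$$|v_{\bar x'}(\bar y)|=|X_{\bar y}X_{\bar y}^*(\bar x',\bar x)|\,|Y_{\bar x}(x,\bar y)|.$$
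Summing first over $\bar x'$ and then over $\bar y$, and using \eqref{e-local2}, we get
\begin{equation}\label{e-v}
\sum_{\bar x'}\|v_{\bar x'}\|^2\le\lambda_1^2\eta^2,\qquad\sum_{|\bar x'-\bar x|\le1/S}\|v_{\bar x'}\|^2\lesssim R^{-2\gamma}\lambda_1^2\eta^2.
\end{equation}
So the terms with $|\bar x'-\bar x|\le1/S$ contribute $O(R^{-2\gamma}\lambda^2\eta^2)$ to $F_m(x)$.

Now let $d=\bar x'-\bar x$ satisfy $|d|>1/S$, and put $\ell=1/(R|d|)<1/S$. Let $\varphi(u)=(\sin(u/2)/(u/2))^2$. For $|y|\le1$, Poisson summation gives
$$\sum_{m\in\Z}\varphi(m/R)e^{imdy}=2\pi R\max\{0,1-|y|/\ell\}.$$
Expanding the squares, we deduce that for $Y=Y_{\bar x'}$ and $v=v_{\bar x'}$,
\begin{align*}
\sum_{m\in\Z}\varphi(m/R)\,\|Y(e^{imd\bar y}v(\bar y))_{\bar y}\|^2&=\frac{2\pi R}\ell\int_\R\|Y1_{[u,u+\ell]}v\|^2\,du\\
&\lesssim R^{1-2\gamma}\lambda_2^2\|v\|^2.
\end{align*}
The last step uses \eqref{e-local2} again. Since $\varphi\ge1/2$ on $[0,1]$, this and \eqref{e-v} give
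$$\sum_{0\le m\le R}F_m(x)\lesssim R^{1-2\gamma}\lambda^2\eta^2.$$

Hence $F_m(x)\le R^{-\gamma}\lambda^2\eta^2$ for all but $O(R^{1-\gamma})$ values of $m$. For each of the exceptional values, we put the interval $a_*+[m/N,(m+1)/N]$ into $E_x$. We do this for every $a_*$, every pair $(s_1,s_2)$ and every part of $T$. The number of intervals is $O(\Lambda^3N^{1-\gamma/2})=O(N^{1-\kappa})$.

By \eqref{e-n2}, the restriction of $G^m$ to the rows with $a\notin E_x$ has $\nn\cdot$-norm at most
$$(R^{-\gamma}\lambda^{\nu-2}\eta^2)^{1/\nu}\lesssim\Lambda^2N^{-2\kappa}\rho_1\rho_2.$$
Summing over the $O(\Lambda^3)$ pieces and recalling that $\epsilon=\kappa/2$, we obtain the proposition.
\end{proof}

\section{Large values of exponential sums}\label{S-4}

We now combine Propositions \ref{pro-trap} and \ref{pro-gain} to prove Theorem \ref{thm-2}.

\begin{prop}\label{pro-sig}
For every $\nu\ge4$ we have $\sigma<7\delta/\nu$.
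\end{prop}

\begin{proof}
Suppose that $\sigma\ge7\gamma$. Put $\zeta=1/\nu$ and $\epsilon=\kappa\zeta/8$. Let $Q$ be a large integer, to be chosen at the end. Let $t_0$ and $n_0$ be given by Proposition \ref{pro-trap}, for a constant $C_1$ which is determined in Step 3.

If $N\le N'\le Q^{t_0}N$, then $M(N)\le Q^{t_0}M(N')$, as one sees by replacing $T$ with $(N/N')T$. So it is enough to estimate $M(N)$ for $N=Q^n$, where $n\ge n_0$ is a large multiple of $t_0$.

Let $P$ be an $N$-sample, and let $T\subset[0,1)$ be $N^{-1}$-separated. Sort the $Q$-adic intervals by the dyadic size of their number of children meeting $T$, from the finest level to the coarsest. This splits $T$ into at most $(C\ln Q)^n$ parts, and we consider one part, again called $T$. There are numbers $d_j$ such that every interval of level $j$ which meets $T$ has between $d_j/2$ and $d_j$ children meeting $T$. In particular $\prod_jd_j\le2^n|T|$. Each magnified matrix for $(j,j']$ has at most
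$$d(j,j']:=\prod_{n-j'\le l<n-j}d_l$$
columns.

\smallskip
{\it Step 1. Good intervals.} By a {\it dyadic interval} we mean an interval $(j,j+t]\subset(0,n]$ with $t\in\{2,4,\ldots,t_0\}$ and $t\mid j$. Consider one with $j>t$, and fix $x_{[j]}$ and $y_{[n-j-t]}$. By \eqref{e-loc}, this fixes $a_j$ and the string $W=b_{(j-t,j]}$. Each row $x_{[j+t]}$ of the magnified matrix determines a string $U=b_{(j,j+t]}$, and only $O(1)$ rows give the same concatenated word. By \eqref{e-h},
$$Q^jx_{[j+t]}=\text{const}\pm a_jh_{z(W)}(u(U))+O(Q^{-t}),$$
with the same constant and the same sign for all rows.

Let $y'=Q^{n-j-t}(y_{[n-j]}-y_{[n-j-t]})\in[0,1)$ be the magnified column variable. Up to factors in the rows and columns, a multiplier as in \eqref{e-mult}, and complex conjugation, the magnified matrix has entries
$$\exp\big(ia_jQ^t\,h_{z(W)}(u(U))\,y'\big).$$
As $U$ runs over all words with $r(U)\asymp Q^{-t}$, the points $h_{z(W)}(u(U))$ form $O(1)$ translates of $Q^t$-samples. The points $y'$ form two $Q^{-t}$-separated sets. So Proposition \ref{pro-gain} provides sets
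$$E=E(j,t,y_{[n-j-t]},W,U),$$
each a union of $O(Q^{(1-\kappa)t})$ intervals of length $Q^{-t}$. They depend only on the data displayed.

Call $(j,j+t]$ {\it good} for $(x,y)$ if $j>t$ and $a_j(x)\notin E$. This property depends only on $(x_{[j+t]},y_{[n-j-t]})$. After restriction to the rows for which $(j,j+t]$ is good, each magnified matrix has $\nn\cdot$-norm at most
\begin{equation}\label{e-good}
CQ^{(\sigma-\kappa+\delta/2)t}\,d(j,j+t]^{(1-\delta)/2}.
\end{equation}
For a unit interval $(j,j+1]$, the estimate \eqref{e-sig} gives the bound
\begin{equation}\label{e-unit}
CQ^{\sigma+\epsilon+\delta/2}\,d(j,j+1]^{(1-\delta)/2}.
\end{equation}
The constants $C$ do not depend on $Q$ or $t_0$.

\smallskip
{\it Step 2. Pairs with many good intervals.} The {\it itinerary} of $(x,y)\in P\times T$ is the partition of $(0,n]$ into the maximal good dyadic intervals and the remaining unit intervals. There are at most $2^n$ itineraries. Fix one, say $0=j_0<\cdots<j_k=n$.

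A pair has this itinerary exactly when each piece of length at least $2$ is good, and each dyadic interval which is not contained in a piece is not good. Every interval tested here has some $j_l$ as its right endpoint. So the indicator function of the itinerary has the form $\prod_l\chi_l(x_{[j_l]},y_{[n-j_l]})$, and Lemma \ref{lem-prod} applies with the bounds \eqref{e-good} and \eqref{e-unit}.

Suppose that the good pieces have total length at least $\zeta n/2$. Then the part of $(e^{iNxy})$ carried by this itinerary has $\nn\cdot$-norm at most
\begin{equation}\label{e-main}
(C\ln^2Q)^n\,N^{\sigma+\epsilon-\kappa\zeta/2}\,N^{\delta/2}|T|^{(1-\delta)/2}.
\end{equation}

\smallskip
{\it Step 3. The remaining pairs.} Call $(x,y)$ {\it exceptional} if its good pieces have total length less than $\zeta n/2$. Fix $y$. For $2t_0<i\le n$ and $t\in\{2,4,\ldots,t_0\}$, let $(j,j+t]$ be the dyadic interval containing $i$. The string $b_{(i-2t,i+t]}$ determines $W$, $U$ and $b_{(j,i]}$. If $(j,j+t]$ is not good, then \eqref{e-coc} shows that $\alpha_i$ lies within $O(Q^{-t})$ of the set
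$$\ln(E\cap[A^{-1},A])+\tau(W,b_{(j,i]}).$$
Cover this neighbourhood by grid intervals of length $Q^{-t}$. This defines a family of targets, with a constant $C_1$ which does not depend on $n$, $t_0$, $P$, $T$ or $y$. The targets not yet specified are taken to be empty.

If $(x,y)$ is exceptional and $n$ is large, then at least $(1-\zeta/2)n-2t_0\ge(1-\zeta)n$ times are trapped for $x$. By Proposition \ref{pro-trap}, each column contains at most $N^{2\zeta\delta}=N^{2\gamma}$ exceptional pairs. Each row contains at most $|T|\le N$ of them. By Schur's test, the exceptional part of $(e^{iNxy})$ has operator norm at most
\begin{equation}\label{e-exc}
N^\gamma|T|^{1/2}\le N^\gamma N^{\delta/2}|T|^{(1-\delta)/2}.
\end{equation}

We add up \eqref{e-main} and \eqref{e-exc} over the itineraries and the parts of the original set $T$. The result is
$$M(N)\le(C\ln^3Q)^n\big(N^{\sigma-3\kappa\zeta/8}+N^\gamma\big).$$
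Now choose $Q$ with $C\ln^3Q\le Q^{\kappa\zeta/8}$. Then $\sigma\le\max\{\sigma-\kappa\zeta/4,\,2\gamma\}<\sigma$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Let $\nu\to\infty$ in Proposition \ref{pro-sig} and \eqref{e-sig}. We find that for every $\epsilon>0$,
\begin{equation}\label{e-lv}
\|(e^{iNxy})_{x\in P,\,y\in T}\|^2\lesssim N^{\delta+\epsilon}|T|^{1-\delta}
\end{equation}
for all $N$-samples $P$ and all $N^{-1}$-separated sets $T\subset[0,1)$. An $N^{-1}$-separated subset of $K$ is a union of $O(1)$ translates of $N$-samples. The theorem follows on putting $\xi=Ny$.
\end{proof}

\section{Fourier decay and the restriction estimate}\label{S-5}

In this section we prove Theorem \ref{thm-1}. Put $p=2/\delta$. After a dilation, we may assume that $g\in\G$ satisfies $|g'(x_0)|=1$. The estimates below are uniform in such $g$.

\begin{lem}\label{lem-loc}
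For all $\epsilon>0$, $N\ge1$ and $f\in L^2(\mu_g)$,
$$\sum_{k\in\Z,\,|k|\le N}\ \sup_{\xi\in[k,k+1]}|\widehat{f\mu_g}(\xi)|^p\lesssim N^\epsilon\|f\|_{L^2(\mu_g)}^p.$$
\end{lem}

\begin{proof}
Choose points $\xi_k\in[k,k+1]$. Divide $g(K)$ by the intervals $[l/N,(l+1)/N)$, choose one point $x$ in each non-empty piece, and call the piece $K_x$. Let $\Sigma(\xi)=\sum_xc_xe^{-i\xi x}$, where $\sum|c_x|^2=1$.

If $|\Sigma(\xi_k)|>v$ for $m$ values of $k$ with $|k|\le N$, then \eqref{e-lv} gives $mv^2\lesssim N^{\delta+\epsilon}m^{1-\delta}$. That is, $m\lesssim N^{1+\epsilon/\delta}v^{-p}$. Also $|\Sigma|\lesssim N^{\delta/2}$. Summing over dyadic values $v\ge1$ and renaming $\epsilon$, we get
\begin{equation}\label{e-lp}
\sum_{|k|\le N}|\Sigma(\xi_k)|^p\lesssim N^{1+\epsilon}.
\end{equation}
Now write
$$\widehat{f\mu_g}(\xi)=\sum_{l\ge0}\frac{(-i\xi/N)^l}{l!}\sum_xc_{x,l}e^{-i\xi x},\qquad c_{x,l}=\int_{K_x}(N(u-x))^lf(u)\,d\mu_g(u).$$
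By the Cauchy--Schwarz inequality, $\sum_x|c_{x,l}|^2\lesssim N^{-\delta}\|f\|^2$. Since $\delta p/2=1$, the lemma follows by applying \eqref{e-lp} for each $l$.
\end{proof}

Power decay is known for measures of this kind, as recalled in the introduction. We include a proof in our exact setting, since it takes only one more average over dilations.

\begin{lem}\label{lem-decay}
There is $c>0$ such that $|\widehat{\mu_g}(\xi)|\lesssim|\xi|^{-c}$.
\end{lem}

\begin{proof}
Write $|\xi|=R^{5/2}$, with $R$ large. Let $\mathcal Z$ be the set of words $w$ which satisfy $r(w)\le1/R$ while no proper prefix does. Then $|\mathcal Z|\asymp R^\delta$, and
$$\widehat{\mu_g}(\xi)=\sum_{V,W\in\mathcal Z}\int e^{-i\xi g\phi_{VW}(u)}|\phi_{VW}'(u)|^\delta d\mu(u).$$
The poles of $\phi_{VW}$ and $g\phi_{VW}$ are $z(W)+O(1/R)$. So \eqref{e-h} gives
$$|\widehat{\mu_g}(\xi)|\lesssim R^{-1/2}+|\mathcal Z|^{-2}\sum_{V,W}|\Psi_W(\lambda_{VW})|,$$
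where $\lambda_{VW}=|\xi\,(g\phi_{VW})'(x_0)|\asymp R^{1/2}$ and
$$\Psi_W(\lambda)=\int e^{-i\lambda h_{z(W)}}|h_{z(W)}'|^\delta d\mu.$$

Let $\pi_W(k)$ be the proportion of those $V\in\mathcal Z$ with $\lambda_{VW}\in[k,k+1)$, and let $p'$ be the exponent conjugate to $p$. By H\"older's inequality and Lemma \ref{lem-loc}, applied to the map $h_{z(W)}$,
$$|\mathcal Z|^{-1}\sum_V|\Psi_W(\lambda_{VW})|\lesssim R^\epsilon\|\pi_W\|_{p'}\le R^\epsilon\Big(\sum_k\pi_W(k)^2\Big)^{1/p}.$$
It therefore suffices to show that the proportion of triples $(V,V',W)\in\mathcal Z^3$ with $|\ln\lambda_{VW}-\ln\lambda_{V'W}|\lesssim R^{-1/2}$ is $O(R^{-\delta/4})$.

Let $z$ and $z'$ be the poles of $g\phi_V$ and $g\phi_{V'}$. If $|z-z'|\le R^{-1/4}$, then by (S2) and \eqref{e-dist} the words $V$ and $V'$ have a common suffix $w$ with $r(w)\lesssim R^{-1/4}$. This happens for a proportion $O(R^{-\delta/4})$ of the pairs. Otherwise, we use the identity
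$$\ln\lambda_{VW}-\ln\lambda_{V'W}=\text{const}+2\ln|u(W)-z'|-2\ln|u(W)-z|.$$
As a function of $u(W)\in I$, the right side is monotone, with derivative of modulus $\asymp|z-z'|$. So $u(W)$ is confined to an interval of length $O(R^{-1/4})$. This happens for a proportion $O(R^{-\delta/4})$ of the words $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Let $q>p$, and let $\mathcal Ef=\widehat{f\mu_g}$. Then $\mathcal E\mathcal E^*$ is convolution with $\widehat{\mu_g}$, and we have to show that it is bounded from $L^{q'}(\R)$ to $L^q(\R)$.

Let $\chi$ be a smooth function which is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Put $\chi_0=\chi$ and $\chi_j(\xi)=\chi(2^{-j}\xi)-\chi(2^{1-j}\xi)$ for $j\ge1$. Let $\mathcal K_j$ be convolution with $\chi_j\widehat{\mu_g}$. By Lemma \ref{lem-decay},
\begin{equation}\label{e-k1}
\|\mathcal K_j\|_{L^1\to L^\infty}\lesssim2^{-cj}.
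\end{equation}

By Lemma \ref{lem-loc} and modulation of $f$, we have $\|1_\Delta\mathcal E\mathcal E^*1_{\Delta'}\|_{L^{p'}\to L^p}\lesssim2^{\epsilon j}$ for all intervals $\Delta,\Delta'$ of length $2^j$. The functions $\widehat{\chi_j}$ are bounded in $L^1$, so the same estimate holds for $1_\Delta\mathcal K_j1_{\Delta'}$. This operator vanishes unless $\Delta$ and $\Delta'$ are within $2^{j+1}$ of each other. Summing over a partition of $\R$ into such intervals and using $p'\le p$, we obtain
\begin{equation}\label{e-k2}
\|\mathcal K_j\|_{L^{p'}\to L^p}\lesssim2^{\epsilon j}.
\end{equation}
Interpolation between \eqref{e-k1} and \eqref{e-k2} gives $\|\mathcal K_j\|_{L^{q'}\to L^q}\lesssim2^{(\epsilon-c(1-p/q))j}$. This is summable in $j$ when $\epsilon$ is small.
\end{proof}

\section{Sums of Cantor sets and the Lagrange spectrum}\label{S-6}

It remains to prove Theorems \ref{thm-3} and \ref{thm-4}.

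\begin{proof}[Proof of Theorem \ref{thm-3}]
Taking $f=1$ in Theorem \ref{thm-1}, we see that the Fourier transform of $\mu_i\circ g_i^{-1}$ lies in $L^q$ for all $q>2/\delta_i$. By H\"older's inequality, the Fourier transform of the convolution lies in $L^q$ for all $q>2/\sum\delta_i$. We can take $q=2$ in case (i) and $q=1$ in case (ii). The claims follow, since the convolution is a probability measure supported on the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-4}]
The statement about $C(2)+C(2)$ follows from Theorem \ref{thm-3}, because $\dim_HC(2)>1/2$.

For the second statement we use Perron's description of $L$ \cite{CF}. It is the set of finite values of $\limsup_{i\to\infty}\lambda_i(\mathbf a)$, where $\mathbf a=(a_i)\in\N^\Z$ and
$$\lambda_i(\mathbf a)=a_i+[0;a_{i+1},a_{i+2},\ldots]+[0;a_{i-1},a_{i-2},\ldots].$$
On $\{1,2\}^\Z$ the maximum of $\lambda_i$ is $\sqrt{12}$, and it is attained only at an alternating sequence.

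Let $\phi_a(x)=1/(a+x)$ for $a=1,2$. Let $\mathcal D$ be the set of words $w11$ with $w\in\{1,2\}^k$. Let $K$ be the attractor of $\{\phi_d\}_{d\in\mathcal D}$, and let $K'$ be the attractor defined by the reversed words. Both are M\"obius Cantor sets, with $I=[1/3,1]$ and $J=[-3,-1]$. If $1/2<s<\dim_HC(2)$, then $\sum_{d\in\mathcal D}\inf_I|\phi_d'|^s\to\infty$ as $k\to\infty$, and the same holds for the reversed words. So we can fix $k$ such that $K$ and $K'$ both have dimension greater than $1/2$.

By compactness, there is $\eta>0$ such that $\lambda_i(\mathbf a)<\sqrt{12}-\eta$ whenever $\mathbf a\in\{1,2\}^\Z$ contains the word $11$ within distance $k+3$ of the position $i$. Choose $v=1212\ldots12$ so long that $\lambda_i>\sqrt{12}-\eta$ at some position of $v$, whatever digits $1$ and $2$ surround it.

For $(x,y)\in K\times K'$, let $\mathbf a(x,y)=\ldots d_{-2}d_{-1}\,v\,d_1d_2\ldots$, with $d_j\in\mathcal D$, be the sequence which has the digits of $x$ to the right of $v$ and those of $y$, read backwards, to the left. By the choice of $\eta$ and $v$, the supremum $m(x,y)$ of $\lambda_i(\mathbf a(x,y))$ is attained at one of the positions of $v$. Concatenate the words $d_{-n}\ldots d_{-1}vd_1\ldots d_n$ for $n=1,2,\ldots$. The resulting sequence has $\limsup\lambda_i=m(x,y)$. Hence $m(x,y)\in L\cap(-\infty,\sqrt{12}]$.

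At each position $i$ of $v$ we have $\lambda_i(\mathbf a(x,y))=g_i(x)+\tilde g_i(y)$, with $g_i,\tilde g_i\in\G$. The finitely many closed sets $\{(x,y):m(x,y)=g_i(x)+\tilde g_i(y)\}$ cover $K\times K'$. So one of them contains a product of cylinders $\phi_w(K)\times\phi_{w'}(K')$. For this $i$,
$$g_i\phi_w(K)+\tilde g_i\phi_{w'}(K')\subset L\cap(-\infty,\sqrt{12}].$$
The maps $g_i\phi_w$ and $\tilde g_i\phi_{w'}$ belong to $\G$, so the left side has positive Lebesgue measure by Theorem \ref{thm-3}.
\end{proof}

\end{document}
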